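\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\End}{\operatorname{End}}
\newcommand{\per}{{\mathrm{per}}}

\begin{document}
\title{Portrait Moduli Spaces in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doyle and Silverman constructed moduli spaces $\Mcal_d^N[\Pcal]$ over $\ZZ$ for degree $d$ endomorphisms of $\PP^N$ with a portrait $\Pcal$, and computed their dimension in characteristic $0$. For every $N$, $d$ and unweighted $\Pcal$, we show that $\Mcal_d^N[\Pcal]$ is flat over $\ZZ$ and has the expected dimension in every characteristic. We also determine its number of geometric components in every odd characteristic $p$. This number is a power of $p$, and it can exceed $1$. The proof computes the Galois group of the preperiodic points of the generic endomorphism.
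\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper describes the reduction modulo primes of the moduli spaces of dynamical systems with marked orbits. An unweighted \emph{portrait} $\Pcal$ consists of finite sets $\Vcal^\circ\subseteq\Vcal$ and a map $\Phi:\Vcal^\circ\to\Vcal$. Doyle and Silverman \cite{DS} construct a $\ZZ$-scheme $\End_d^N[\Pcal]$, whose points are degree $d$ endomorphisms $f$ of $\PP^N$ together with injections $\Vcal\to\PP^N$ carrying $\Phi$ to $f$, and its geometric quotient $\Mcal_d^N[\Pcal]$ by $\mathrm{SL}_{N+1}$. Their main theorem \cite[Theorem~1.1]{DS} says that the fiber over $\QQ$, if non-empty, has the expected dimension. We show that the dimension never jumps at a prime, but that the number of components sometimes does.

Throughout, ``period'' means exact period, and $v_p$ is the $p$-adic valuation. The generic endomorphism has
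\[
 \nu(n)=\sum_{m\mid n}\mu(n/m)\,(1+d^m+\dots+d^{Nm})
\]
points of period $n$. We say that $n$ is \emph{full} if $\Pcal$ has $\nu(n)$ vertices of period $n$. Let $S_p(\Pcal)$ be the set of full $n$ such that $np^j$ is also full for some $j\ge1$.

\begin{theorem}\label{main}
Let $N\ge1$ and $d\ge2$, let $\Pcal$ be an unweighted portrait with $\Mcal_d^N[\Pcal]\ne\emptyset$, and let $k$ be an algebraically closed field of characteristic $p$.
\begin{itemize}
\item[(a)] The scheme $\Mcal_d^N[\Pcal]$ is flat over $\ZZ$. The fiber $\Mcal_d^N[\Pcal]\otimes k$ is non-empty and has pure dimension $\dim(\Mcal_d^N\otimes\QQ)+N\cdot\#(\Vcal\smallsetminus\Vcal^\circ)$. Further, $\End_d^N[\Pcal]\otimes k$ is a reduced local complete intersection.
\item[(b)] If $p$ is odd, then $\Mcal_d^N[\Pcal]\otimes k$ has exactly $p^e$ irreducible components, where
\[
 e=\sum_{n\in S_p(\Pcal)}\max\{v_p(n)-1,0\}.
\]
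\item[(c)] If $p=2$, then it has at least $2^e$ irreducible components, where $e=\sum_{n\in S_2(\Pcal)}\max\{v_2(n)-2,0\}$.
\end{itemize}
\end{theorem}

Thus in odd characteristic the moduli space is irreducible unless $\Pcal$ contains all the cycles of two periods $n$ and $np^j$ with $p^2\mid n$. The portrait consisting of all cycles of periods $p^2$ and $p^3$ gives a space that is irreducible over $\mathbb C$ by \cite{GT}, but has exactly $p$ components modulo $p$.

We deduce (b) from a computation of monodromy. Let $X$ be the set of preperiodic points of the generic endomorphism $f$ over $k$, and let $A$ be the group of permutations of $X$ that commute with $f$. We will see that $X$ is separable over $k(\End_d^N)$. Let $G\subseteq A$ be its Galois group. Choose a point $x_i$ in each $n$-cycle. If $\sigma\in A$ satisfies $\sigma x_i=f^{c_i}(x_{\tau(i)})$, then its \emph{gyration} is
\[
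 \gamma_n(\sigma)=\sum_i c_i\in\ZZ/n\ZZ .
\]
This is a homomorphism, independent of the choices. We write $\gamma=(\gamma_n)_{n\ge1}$.

\begin{theorem}\label{galois}
If $p$ is odd, then $G$ is equal to
\[
 A':=\bigl\{\sigma\in A:\ \gamma_{np}(\sigma)\equiv\gamma_n(\sigma)\bmod p^{v_p(n)-1}\ \text{whenever }p^2\mid n\bigr\}.
\]
\end{theorem}

We do not determine $G$, or the exact number of components, when $p=2$.

\begin{remark}
Weights cannot be allowed in Theorem~\ref{main}(a). For $N\ge2$, the complex $d$th power map has critical cycles of every period. So a portrait with $r$ cycles of distinct periods, each having one vertex of weight $2$, has a non-empty moduli space, although its expected dimension $\dim\Mcal_d^N-r$ is negative for large $r$. For $N=1$ and $p\mid d$, inseparable maps give the same failure in characteristic $p$.
\end{remark}

Section~\ref{earlier} reviews related work. Section~\ref{degenerate} introduces orbits of degenerate maps and proves Theorem~\ref{main}(a). In Section~\ref{germs} we derive the gyration congruences from the geometry of cycles near a parabolic point. We prove Theorem~\ref{galois} for quadratic maps of $\PP^1$ in Section~\ref{quadratic} and in general in Section~\ref{general}. Section~\ref{components} counts components.

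\section{Earlier Results}\label{earlier}

In characteristic $0$, the Galois group of the periodic points of $z^d+c$ is as large as possible, by work of Bousch \cite{Bo}, Lau--Schleicher \cite{LS} and Morton \cite{Mo}. Building on this, Fakhruddin \cite{Fa} proved that the monodromy of $\End_d^N$ is transitive on the points of each preperiod and period. Gorbovickis and Taflin \cite{GT} proved irreducibility for any number of marked cycles. These results imply irreducibility modulo $p$ for a fixed portrait and all but finitely many unspecified $p$. Fakhruddin \cite[Lemma~2.2]{Fa} also observed that the scheme $f^m(P)=f^n(P)$ is flat, by the argument we use for Theorem~\ref{main}(a).

In characteristic $p$, attention has centered on the dynatomic curves of $z^d+c$. Their reduction is studied in \cite{DKO} and their gonality in \cite{DP}. We know of no earlier determination of the components of $\Mcal_d^N[\Pcal]$ modulo all odd primes.

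Several of our tools are borrowed. Gyration was introduced by Boyle and Krieger \cite{BK}. The study of monodromy through automorphisms of a shift goes back to Blanchard, Devaney and Keen \cite{BDK}. Skew products are used to construct monodromy in \cite{GT}. The rescaling limit $\xi+1+u/\xi$ in Section~\ref{quadratic} is familiar from Epstein \cite{Ep} and Kiwi \cite{Ki}. Section~\ref{germs} starts from the work of Lindahl and Rivera-Letelier \cite{LRL}, who computed the distance from the cycles of a minimally ramified germ to its fixed point.

\section{Degenerate Maps and the Dimension of the Fibers}\label{degenerate}

Let $E=\End_d^N\otimes k$. It is the complement of the irreducible resultant hypersurface in a projective space $\PP^M$. A point has \emph{type} $(m,n)$ and \emph{size} $m+n$ if it has preperiod $m$ and period $n$. \emph{Siblings} are distinct non-periodic points with the same image.

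For $F\in\PP^M$, an \emph{orbit} of $F$ is a sequence $(P_i)_{i\ge0}$ with $F(P_i)\wedge P_{i+1}=0$. Thus a base point of $F$ may be followed by any point. The orbits with $P_{m+n}=P_m$ form a projective scheme $W_{m,n}$ over $\PP^M$, locally cut out by $N(m+n)$ equations in $\PP^M\times(\PP^N)^{m+n}$. It is \'etale over $\PP^M$ at each reduced isolated point of a fiber. We call eventually periodic orbits \emph{simple} if they are such points in every $W_{m,n}$ containing them. When only periodic orbits are under discussion, we take $m=0$.

We use the usual specialization principle. A simple orbit lifts uniquely to $X$, and the monodromy of any family on its simple orbits is induced by elements of $G$. An inertia group fixes the lift of an orbit that is simple in the closed fiber. Each argument below involves only finitely many types at a time.

Let $H=\{x_0=0\}$, and let $f'=[F_1':\dots:F_N']$ be an endomorphism of $H$ of degree $d$. (For $N=1$, $H$ is a point.) Let $F_j$ be generic forms restricting to $F_j'$. By Bertini's theorem, their common zero scheme $B$ consists of $d^N$ reduced points outside $H$.

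\begin{lemma}\label{hyperplane}
\textup{(a)} The periodic orbits of $F^0=[0:F_1:\dots:F_N]$ are those of $f'$ and the periodic sequences in $B$. The latter are simple, and the former are simple if they are simple for $f'$.

\textup{(b)} Let $f'$ be generic, $C$ a generic form of degree $d-1$, and $t$ transcendental. Then all eventually periodic orbits of $f_t=[tx_0C:F_1:\dots:F_N]$ are simple. Hence the same holds for the generic endomorphism of $\PP^N$.
\end{lemma}

\begin{proof}
(a) If $P_{i+1}\notin H$, the equation $F^0(P_i)\wedge P_{i+1}=0$ is scheme-theoretically equivalent to $P_i\in B$. If no $P_i$ lies in $B$, the equations say that $P_i\in H$ and $f'(P_i)=P_{i+1}$.

(b) We use induction on $N$ and work $t$-adically. A point outside the residue discs of $B$ is attracted to $H$, and its image reduces to a point of $H$. On those discs, $f_t$ is an \'etale map with constant coefficients followed by dilation by $t^{-1}$. So a cycle outside $H$ lies in these discs and is repelling. A cycle in $H$ has the eigenvalues of $f'$ and a normal eigenvalue that is a non-zero constant times a positive power of $t$.

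It remains to see that no preperiodic point is critical. On $H$ this holds because $C$ does not vanish at the preperiodic points of $f'$. The preimages outside $H$ of a point $Q\in H$ are cut out on $\{C=0\}$ by $[F_1:\dots:F_N]=Q$, and they are reduced by Bertini's theorem. All their iterated preimages lie in the residue discs of $B$.
\end{proof}

Let $G^\per$ be the image of $G$ in the permutations of the periodic points.

\begin{corollary}\label{inertia}
The group $G^\per$ is topologically generated by the inertia groups of the prime divisors of $E$.
\end{corollary}

\begin{proof}
By Lemma~\ref{hyperplane}, $W_{0,n}$ is finite \'etale near a point of the resultant hypersurface. Now use purity of the branch locus and the simple connectedness of $\PP^M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(a)}]
Let $S=\End_d^N\times(\PP^N)^{\Vcal\smallsetminus\Vcal^\circ}$, which is smooth over $\ZZ$. The scheme $\End_d^N[\Pcal]$ is locally cut out by $N\cdot\#\Vcal^\circ$ equations in $S\times(\PP^N)^{\Vcal^\circ}$, and it is quasi-finite over $S$ by \cite[Theorem~9.1]{DS}. Hence it is a flat local complete intersection over $S$. In particular, every component of $\End_d^N[\Pcal]\otimes k$ dominates $S\otimes k$. The projection is generically \'etale by Lemma~\ref{hyperplane}, so this fiber is reduced.

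Lemma~\ref{hyperplane} also shows that in every characteristic the generic map has $\nu(n)$ points of period $n$, and that each preperiodic or generic point has $d^N$ preimages. So the number of models of $\Pcal$ over the generic point of $S\otimes k$ is independent of $k$, and all fibers are non-empty.

The structure sheaf of $\Mcal_d^N[\Pcal]$ consists of invariant functions, so it has no $\ZZ$-torsion. Its geometric points are the orbits of the connected group $\mathrm{SL}_{N+1}$, which acts with finite stabilizers. This gives the dimension. It also shows that $\Mcal_d^N[\Pcal]\otimes k$ and $\End_d^N[\Pcal]\otimes k$ have the same number of irreducible components.
\end{proof}

\section{Parabolic Germs and the Gyration Congruences}\label{germs}

From now on $p>0$. A series $\bar h=z+a_2z^2+a_3z^3+\cdots$ in characteristic $p$ is \emph{minimally ramified} if $\bar h^{p^a}(z)-z$ has order $2+p+\dots+p^a$ for every $a\ge0$. When $a_2\ne0$, put $\iota=a_3/a_2^2$. This is the \emph{index} of $\bar h$, that is, the residue of $dz/(z-\bar h(z))$. We use the following criterion \cite[Theorem~E]{LRL}, due for odd $p$ to Rivera-Letelier \cite[Exemple~3.19]{RL}.
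\begin{quote}
The series $\bar h$ is minimally ramified if and only if $a_2\ne0$, $\iota\ne1$, and, when $p=2$, also $\iota\ne0$.
\end{quote}
Put $\kappa=1$ for odd $p$ and $\kappa=2$ for $p=2$.

\begin{lemma}\label{wild}
Let $h$ be a power series with integral coefficients over a complete algebraically closed field of characteristic $p$ with valuation $v$. Suppose that $h(0)=0$, that $v(h'(0)-1)=1$, that the reduction of $h$ is minimally ramified, and that the fixed points of each $h^{p^a}$ in the open unit disc are simple. Then the disc contains exactly one cycle $C_a$ of period $p^a$ for each $a\ge1$.
\begin{itemize}
\item[(a)] If $a>\kappa$ and an isometry acts on $C_a$ and $C_{a+1}$ as $h^{r_a}$ and $h^{r_{a+1}}$ respectively, then $r_{a+1}\equiv r_a\pmod{p^{a-\kappa}}$.
\item[(b)] Let $p$ be odd and let $h$ be defined over $k'[[t]]$, with $k'$ algebraically closed and $v(t)=1$. Then the Galois group of $C_1\cup C_2$ over $k'((t))$ is $\ZZ/p\ZZ\times\ZZ/p^2\ZZ$.
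\end{itemize}
\end{lemma}

\begin{proof}
By Weierstrass preparation, $h^{p^a}(z)-z$ is a unit times $F_0F_1\cdots F_a$, where $F_0=z(z-\beta)$ and $F_i$ is monic of degree $p^i$ with set of roots $C_i$. We have $v(\beta)=v(h'(\beta)-1)=1$. Put $\theta=1-1/p$ and $\rho_0=2$. For $i\ge1$ put $\rho_i=v(\mu_i-1)$, where $\mu_i$ is the multiplier of $C_i$.

For $y\in C_i$ and $a>i$, the value $F_a(y)$ is a unit times $(\mu_i-1)^{\theta p^{a-i}}$, and likewise at the two fixed points. Since $h$ is an isometry, $v(F_i(x))$ is constant for $x\in C_a$. Computing the resultant of $F_i$ and $F_a$ in two ways gives
\begin{equation}\label{res}
 v(F_i(x))=\theta\rho_i\qquad(x\in C_a,\ 0\le i<a).
\end{equation}
Hence, for $x\in C_a$ and $v_p(l)=j<a$,
\[
 v(h^l(x)-x)=\delta_j:=\theta(\rho_0+\dots+\rho_j).
\]
Differentiating $h^{p^i}(z)-z$ at a point of $C_i$ gives
\[
 \rho_i=\delta_{i-1}+\sum_{j<i}\theta p^{i-j}\delta_j .
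\]
Thus $\rho_1=p\delta_0$, and $\rho_i=(2p-1)\rho_{i-1}$ for $i\ge2$.

(a) Let $x\in C_{a+1}$, and let $y$ be a closest point of $C_a$. Then $v(x-h^ly)=\min\{v(x-y),v(y-h^ly)\}$ for all $l$. If $v(x-y)\le\delta_{a-\kappa-1}$, then summing over $l$ gives
\[
 \theta\rho_a\le p^\kappa\delta_{a-\kappa-1}+\sum_{j<a-\kappa}\theta p^{a-j}\delta_j=p^\kappa\rho_{a-\kappa}.
\]
This is impossible, because $\theta(2p-1)^\kappa>p^\kappa$. So the points of $C_a$ with $v(x-y)>\delta_{a-\kappa-1}$ form exactly one orbit of $h^{p^{a-\kappa}}$. The isometry shows that $h^{r_a-r_{a+1}}y$ is one of them, which proves (a).

(b) Let $x\in C_2$ and $y\in C_1$, let $K=k'((t))$, and let $L=K(x,y)$. By \eqref{res}, $\sum_{y'\in C_1}v(x-y')=\theta p\delta_0<p\delta_0$. Distinct points of $C_1$ differ by elements of valuation $\delta_0$, so all terms of this sum are equal. Hence $w=x-y$ has valuation $\theta\delta_0=2(p-1)^2/p^2$, and $p^2$ divides $[L:K]$.

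Suppose that $[L:K]=p^2$. Then the normalized valuation $v_L(w)$ is prime to $p$. So each $\sigma\ne1$ has lower ramification number
\[
 v_L(\sigma w/w-1)\ge p^2(\delta_0-\theta\delta_0)=2(p-1).
\]
All upper ramification breaks of $L/K$ are therefore at least $2(p-1)$. On the other hand $v(y)=\theta$ by \eqref{res}, so $K(y)/K$ has degree $p$ and break $p(\delta_0-\theta)=p-1$. This is a contradiction, since upper numbering passes to quotients \cite[Chapter~IV]{Se}.
\end{proof}

\begin{lemma}\label{tame}
Let $h\in k'[[t,z]]$ fix $0$, with $k'$ algebraically closed. Suppose that $h'(0)-\zeta$ has valuation $1$, where $\zeta$ has finite order $q>1$. Suppose also that $\bar h^q\ne z$. Then the gyration on the points of period $q$ in the open unit disc maps the Galois group of $k'((t))$ onto $\ZZ/q\ZZ$.
\end{lemma}

\begin{proof}
The Weierstrass polynomial of $(h^q(z)-z)/z$ is Eisenstein, and its roots have period $q$. The product $y$ of one point from each cycle has valuation $1/q$. The reduction of $\sigma y/y$ is $\zeta^{\gamma_q(\sigma)}$, and this tame character has order $q$.
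\end{proof}

\begin{proposition}\label{upper}
For all $N$, $d$ and $p$, every $\sigma\in G$ satisfies
\[
 \gamma_{np}(\sigma)\equiv\gamma_n(\sigma)\pmod{p^{v_p(n)-\kappa}}\qquad\text{whenever }v_p(n)>\kappa.
\]
\end{proposition}

\begin{proof}
Let $g=f^q$ with $p\nmid q$, and write $\gamma^g$ for gyration with respect to $g$. Checking on rotations and exchanges of cycles gives
\[
 q\gamma^g_{p^a}\equiv\sum_{m\mid q}m\gamma_{mp^a}\pmod{p^a}.
\]
By induction on $q$, it suffices to prove that $\chi=\gamma^g_{p^{a+1}}-\gamma^g_{p^a}\bmod p^{a-\kappa}$ vanishes on $G$. By Corollary~\ref{inertia}, it suffices to show that $\chi$ is unramified at each $f_0\in E(k)$.

Choose an affine chart containing the fixed points of $f_0^{qp^{a+1}}$. In this chart replace $g$ by $g+u$, where $u$ runs over the space $T$ of polynomial maps of a large fixed degree. Let $O$ be the completed local ring of $E\times T$ at $(f_0,0)$. The given fixed points deform to a finite flat $O$-scheme. It is \'etale at the generic point of $u=0$, and $\chi$ extends to a character of the fundamental group of its \'etale locus. If this character is unramified at every height one prime of $O$, then it is trivial by purity, and we are done.

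As $u$ varies, the $3$-jets of $g+u$ at any $2p^{a+1}$ distinct points take arbitrary values. So outside codimension $2$ in $E\times T$, at most one cycle of period dividing $p^{a+1}$ has eigenvalue $1$. Moreover, this eigenvalue is simple, and the return map on the formal center curve satisfies the criterion for minimal ramification. Fix a height one prime with such a cycle, say of period $p^b$.

Center the return map $(g+u)^{p^b}$ at a fixed point in one of the residue discs of this cycle. Its linear part splits as $(\lambda,M_0)$, with $\lambda\equiv1$ and $M_0-1$ invertible over the valuation ring. The recursion for an invariant curve tangent to the $\lambda$-direction only divides by the invertible matrices $\lambda^j-M_0$. So the curve is the graph of an integral power series. Since $M_0^{p^j}-1$ is also invertible, the curve contains all points of $p$-power period in the disc.

Now apply Lemma~\ref{wild}(a) on this curve, after rescaling $v$. An element of inertia preserves residue discs and distances. Its gyration in period $p^{b+j}$ is therefore $p^br_j$ for $j\ge1$, and it is $0$ in periods dividing $p^b$. Hence $\chi$ vanishes on it.
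\end{proof}

\section{Quadratic Rational Maps}\label{quadratic}

In this section $p$ is odd and $(N,d)=(1,2)$. Let $X_s$ be the set of points of size at most $s$. A cycle is \emph{resonant} if its multiplier is a root of unity.

\subsection{A Rescaling Limit}
Consider $f(x)=\lambda x+b/(x-1)$, whose graph is
\begin{equation}\label{graph}
 (x-1)(y-\lambda x)=b .
\end{equation}
For $\lambda$ transcendental and $b=0$, all eventually periodic orbits $(x_i)$ are simple. We label each by a word, with the letter $1$ where $x_i=1$, the letter $\infty$ where $x_i=\infty$, and the letter $0$ elsewhere. Thus $x_i=\lambda^{-j}$ if the next $1$ is $j\ge0$ steps ahead, and $x_i=0$ if only zeros remain. This labels $X$. A \emph{block} of length $j$ is a maximal subword $0^{j-1}1$.

At $\lambda=\infty$ the curve consists of the vertical lines $x=0$ and $x=1$ and the line $y=\infty$. Exchanging the vertical lines shows that some element of $G$ exchanges the letters $0$ and $1$ in all periodic words.

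Fix $g\ge2$. Let $R=k[[\pi]]$ and $\lambda=\lambda_0+\pi$, where the order of $\lambda_0$ is the prime-to-$p$ part of $g$. Then $c=\lambda^g-1$ satisfies
\begin{equation}\label{small}
 |c|<|\lambda^j-1|\qquad\text{whenever }g\nmid j .
\end{equation}
Put $b=\lambda^{1-g}c^2u$. Let $\Pi_g\subseteq G$ be the Galois group over the fraction field of the ring $R\langle u\rangle$ of restricted power series.

Let $w$ be a word not containing $0^g1$. A \emph{node} of $w$ is a position from which it reads $10^{g-1}1$. Substitute $x_i=\lambda^{-j}(1+c\xi_i)$, with $j$ as above. At a node, \eqref{graph} becomes
\begin{equation}\label{node}
 \xi_i(\xi_{i+1}-\lambda^g\xi_i-1)=u .
\end{equation}
By \eqref{small}, at any other $1$ it becomes $\xi_i\equiv0$, and at a $0$ it becomes $\xi_i\equiv\xi_{i+1}$. These congruences are modulo $\pi R\langle u,\xi\rangle$. For the fixed point $0^\infty$ we substitute $x=c\xi$ and get $\xi\equiv0$.

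If $w$ has no node, the system has a unique solution, defined over $R\langle u\rangle$. So $\Pi_g$ fixes $w$. A cycle of this kind that contains a $1$ is repelling for $0<|u|\le1$, because $|f'|>1$ at each $1$ and $|f'|=1$ at each $0$. The fixed points $0^\infty$ and $\infty$ have multipliers $\lambda+O(c^2)$ and $\lambda^{-1}$. So none of these cycles is resonant.

\begin{lemma}\label{merge}
Let $w$ be a periodic word whose longest block has length $g$, and which also has a shorter block. Then an element of $\Pi_g$ takes $w$ to a word obtained by changing a non-empty set of its nodes to $0$. In particular, the new word has a longer block.
\end{lemma}

\begin{proof}
Choose a node $i$ such that $i+g$ is not a node. Modulo $\pi$, the system can be solved backwards from position $i+g$ by monic equations of degree at most $2$. So it defines a finite $R\langle u\rangle$-algebra, in which $\xi_i^2+\xi_i+u\equiv0$.

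Consider the solution labeled $w$. The minimal polynomial of its coordinate $\xi_i$ reduces to a power of the irreducible polynomial $\xi^2+\xi+u$. At $u=0$ it therefore has a root congruent to $-1$. Hence some conjugate solution has $x_i\ne1$ at $u=0$. By \eqref{node}, every solution at $u=0$ is labeled by a word obtained from $w$ by changing some nodes to $0$.
\end{proof}

Let $Z$ be the cycle $(0^{g-1}1)^\infty$. The parameters in the next lemma lie in $R$, and the inertia groups are taken on the $u$-line over an algebraic closure of the fraction field of $R$.

\begin{lemma}\label{J}
There are parameters $u_n$ for $0\le n<g$, and $u_\zeta$ for each root of unity $\zeta\ne1,-3$, whose inertia groups $J_n$ and $J_\zeta$ have the following properties.
\begin{itemize}
\item[(a)] For $n\ge1$, the group $J_n$ acts on $X_{g+1}$ as a transposition of siblings of type $(g+1-n,n)$.
\item[(b)] The group $J_0$ acts on $X_{g+1}$ as an involution exchanging the cycles $(0^g1)^\infty$ and $(0^{g-1}11)^\infty$ and fixing all else. At $u_0$ these merge into a $(g+1)$-cycle with minimally ramified return map, the other $(g+1)$-cycles are repelling, and the multiplier of $Z$ is not $1$. The difference of two merging points has valuation $1/2$.
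\item[(c)] The group $J_\zeta$ fixes $X_{g+1}$, and the multiplier of $Z$ takes the value $\zeta$ to first order at $u_\zeta$.
\item[(d)] At all these parameters, no cycle of period at most $g$ other than $Z$ is resonant.
\end{itemize}
\end{lemma}

\begin{proof}
A word beginning with $0^{g-1}1$ has size at least $g$. It follows that the words of size at most $g+1$ that contain a node or $0^g1$ are these:
\begin{itemize}
\item[(i)] the points of $Z$ and their preimages;
\item[(ii)] the points of the two cycles in (b);
\item[(iii)] the words $a0^{g-1}1T_n$, where $a\in\{0,1\}$, $1\le n<g$ and $T_n=(0^{n-1}1)^\infty$.
\end{itemize}
This proves (d). For $Z$, equation \eqref{node} gives $\xi\equiv-u$. So $Z$ and its preimages are rational over the fraction field of $R\langle u\rangle$. For $|u|=1$ its multiplier is congruent to $1-1/u$, and Hensel's lemma gives $u_\zeta\equiv1/(1-\zeta)\not\equiv1/4$.

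For $|y|\le1$ and $|y-\lambda|>|c|$, let $\psi(y)=\lambda^{1-g}(1+c\eta(y))$ be the preimage of $y$ under $f^g$ that follows the letters $0^{g-1}1$. Then $\eta(y)\equiv0$, and the preimages $x=1+c\xi$ of $\psi(y)$ satisfy
\[
 \xi(\eta(y)-\lambda^g\xi-1)=u .
\]
Taking $y=T_n$ gives the two points in (iii), and taking $y=x$ gives the two cycles in (ii). In each case Weierstrass preparation gives a quadratic with discriminant congruent to $1-4u$. Let $u_n$ and $u_0$ be the unique zeros of these discriminants. They are simple and congruent to $1/4$, so there the multiplier of $Z$ is congruent to $-3\ne1$. It remains to show that the $u_n$ are distinct and to examine the germ at $u_0$.

For $u\equiv1/4$, the disc $\Delta=\{\xi\equiv-1/2\}$ contains a unique critical point $\omega$, and $f$ maps $\Delta$ with degree $2$ onto $\{|\eta|<1\}$. At $u_n$ with $n\ge1$ we have $f^{g+1}(\omega)=T_n$, so $\omega$ has eventual period $n$.

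Now take $u=u_0$. The disc $\psi(\Delta)$ lies in $\{|\eta|\le|\pi|\}$. So the parabolic point lies in a disc strictly smaller than $\Delta$ that $f^{g+1}$ maps onto $\Delta$. The degree is $2$, since otherwise the point would be repelling. If the radii are $r<r'$, then the Taylor coefficients at the parabolic point satisfy $|a_2|r^2=r'$ and $|a_j|r^j\le r'$. After scaling we get
\[
 f^{g+1}(z)=z+z^2+a_3z^3+\cdots,\qquad |a_j|\le(r/r')^{j-2}<1 .
\]
This germ is minimally ramified. The disc $|z|\le1$ is invariant and contains $\omega$, so $\omega$ returns to $\Delta$ exactly at the multiples of $g+1$. Hence $u_0\ne u_n$ for $n\ge1$.
\end{proof}

Small periods need a second family. For a root of unity $\zeta$, let $J'_\zeta$ be the inertia group of $\lambda x+1+b/x$ at $\lambda^{-1}=\zeta$, where $b$ is now a transcendental constant. The multiplier at $\infty$ is $\lambda^{-1}$. Let $f_0$ be the reduction.

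\begin{lemma}\label{Jprime}
\textup{(a)} The only resonant fixed point of $f_0$ is $\infty$.

\textup{(b)} If $\zeta$ has order $m\in\{1,2\}$, then $\infty$ is the only multiple fixed point of $f_0^m$. Exactly one cycle of each of the periods $mp$ and $mp^2$ reduces to $\infty$, and the rotation numbers of $J'_\zeta$ on these two cycles take all values in $(\ZZ/p\ZZ)^2$.

\textup{(c)} If $\zeta\ne-1$, then $J'_\zeta$ fixes a point of each period $n\ge3$.
\end{lemma}

\begin{proof}
(a) The finite fixed points satisfy $(\lambda-1)x^2+x+b=0$. Their multipliers $2\lambda-1+1/x$ are transcendental.

(b) For $m=1$, the point $\infty$ is a double fixed point, with index $1-b$ by the residue theorem. So Lemma~\ref{wild}(b) applies.

For $m=2$, the five fixed points of $f_0^2$ are $\infty$, three times, and the two finite fixed points of $f_0$. If the latter have multipliers $\mu_1,\mu_2$, then the index of $f_0^2$ at $\infty$ is $\iota=1-\sum(1-\mu_i^2)^{-1}$. As $b\to0$, one $\mu_i$ tends to $-1$ and the other to $\infty$, so $\iota$ is transcendental. Since $\lambda^{j-1}-1$ is a unit for even $j$, an integral change of coordinate makes the germ of the family at $\infty$ odd. It then induces a germ in the variable $z^2$ with multiplier $\lambda^{-2}$. A direct expansion shows that the reduction of this germ has $a_2\ne0$ and index $\iota-1/2$. Apply Lemma~\ref{wild}(b) to it.

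(c) At $b=0$, the periodic orbit $(0,\dots,0,-1/\lambda)$ of the curve $x(y-\lambda x-1)=0$ is a reduced isolated point of its fiber in $W_{0,n}$. So it deforms to such a point for $f_0$.
\end{proof}

\subsection{Exchanging Cycles}
A \emph{swap} is an involution of the points of period $n$ that exchanges two cycles and fixes the other cycles pointwise. Suppose that $G$ induces a swap. The orbits on $n$-cycles of the group generated by its conjugates will be called \emph{classes}. They are permuted by $G$. In particular, \emph{an element of $G$ that fixes a member of a class preserves that class}.

\begin{lemma}\label{swaps}
Let $n\ge3$. The conjugates of the swap given by Lemma~\ref{J}\textup{(b)}, with $g=n-1$, generate the kernel of $\gamma_n$ on the points of period $n$.
\end{lemma}

\begin{proof}
The groups $\Pi_g$ with $g\ge3$ fix all periodic words without $00$. By Lemma~\ref{merge}, together they take every $n$-cycle containing $00$ to $0^{n-1}1$. Exchanging letters gives groups $\Pi'_g$ with the symmetric properties.

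The class $\Omega$ of $0^{n-1}1$ contains $0^{n-2}11$. It is preserved by the $\Pi'_g$ with $g\ge3$, so it contains every $n$-cycle with $11$, including $1^{n-1}0$. It is then preserved by the $\Pi_g$ with $g\ge3$, so it contains every $n$-cycle with $00$. Thus there is only one class.

Choose base points in the cycles, compatibly along a spanning tree of swaps. The generated group then consists of all permutations of the base points, combined with rotations that have sum $0$ and are all divisible by some $n'\mid n$. We must show that $n'=1$. The orbits of this group on points are permuted cyclically by $f$, and there are $n'$ of them. An element $\sigma\in G$ that fixes a point preserves all these orbits, and so $\gamma_n(\sigma)\equiv0\pmod{n'}$.

Let $n\in\{3,4\}$. Take $\zeta$ of order $n$ if $p\nmid n$, and $\zeta=1$ if $n=p=3$. The group $J'_\zeta$ fixes a point of period $n$. Its gyration on the cycles reducing to $\infty$ is surjective, by Lemmas~\ref{tame} and~\ref{Jprime}. The cycles reducing elsewhere contribute multiples of the prime dividing $n$. Hence $n'=1$.

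Let $n\ge5$ and $2\le j\le n-2$. Applying Lemma~\ref{merge} repeatedly takes the point $1^j0^{n-j}$ to $10^{n-1}$, using elements that fix a point of period $n$. Symmetrically, such elements take it to $1^j01^{n-j-1}$. Taking $j=2$ and $j=3$, we see that a point and its image under $f$ lie in the same orbit. Hence $n'=1$.
\end{proof}

\subsection{Independence of Characters}
Let $\Lambda=\gamma(A')$. For each $n$ prime to $p$, the $p$-primary part of $\Lambda$ in the periods $np^a$ consists of the sequences $x_a\in\ZZ/p^a\ZZ$ with $x_{a+1}\equiv x_a\bmod p^{a-1}$. Such a sequence has a limit $x_\infty\in\ZZ_p$. The quantities $x_\infty$ and $(x_a-x_\infty)/p^{a-1}$ identify this group with $\ZZ_p\times\prod_{a\ge1}\ZZ/p\ZZ$. Hence the characters of $\Lambda$ of order $p$ are spanned by
\[
 \alpha_m=\frac{\gamma_{mp}-\gamma_{mp^2}}{p^{v_p(m)}}\bmod p\quad(m\ge1),\qquad
 \beta_m=\gamma_{mp^2}\bmod p\quad(p\nmid m).
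\]
Those of prime order $\ell\ne p$ are spanned by the $\gamma_{m\ell^i}\bmod\ell$ with $\ell\nmid m$ and $i\ge1$.

We also have \emph{signs}. These are the sign of the permutation of the $n$-cycles for $n\ne2$, which we give size $n$, and the sign of the permutation of the points of type $(m,n)$ for $m\ge2$, which we give size $m+n$.

\begin{lemma}\label{independent}
For each prime $\ell$, the listed characters of order $\ell$, including the signs when $\ell=2$, are linearly independent on $G$.
\end{lemma}

\begin{proof}
On the inertia group of a family with reduction $f_0$, the gyration $\gamma_n$ is a sum of contributions from the cycles of $f_0$. A cycle of period $e\mid n$ contributes a multiple of $e$, since inertia preserves residue discs. It contributes $0$ unless its points are multiple fixed points of $f_0^n$. Therefore only multiple fixed points of $f_0^m$ affect $\alpha_m$ and $\beta_m$. Likewise, only resonant cycles of period dividing $m$ affect $\gamma_{m\ell^i}\bmod\ell$.

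Suppose that there is a non-trivial relation. If $\ell=p$, let $m$ be the largest index in it. Use $J'_1$ if $m=1$, $J'_{-1}$ if $m=2$, and $J_0$ with $g=m-1$ if $m\ge3$. The characters of smaller index vanish on this group, and only one cycle of $f_0$ contributes in index $m$. By Lemma~\ref{Jprime}(b), or by Lemma~\ref{wild}(b) applied to the subgroup of index $2$ in $J_0$, the characters of index $m$ are independent on it. This is a contradiction.

If $\ell\ne p$, let $m$ be maximal such that some $\gamma_{m\ell^i}$ occurs, and let $s$ be the largest size of a sign that occurs.

Suppose that a gyration occurs, and that either $s\le m+1$ or no sign occurs. Choose $\zeta\ne-3$ of order $\ell^i$. This is possible because $-1\ne-3$. Use $J'_\zeta$ if $m=1$, and $J_\zeta$ with $g=m$ otherwise. All signs in the relation vanish on this group. Only $\infty$, respectively $Z$, contributes to the gyrations, and among the periods in the relation it contributes only in period $m\ell^i$. By Lemma~\ref{tame} that contribution is non-zero modulo $\ell$, a contradiction.

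In the remaining case, either no gyration occurs or $s\ge m+2$. If $s=1$, the exchange of letters gives a contradiction. Otherwise $s\ge3$. Take $g=s-1$ and the group $J_n$ that corresponds to a sign of size $s$ in the relation. By Lemma~\ref{J}, this sign is the only character in the relation that is non-trivial on $J_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{galois} for $(N,d)=(1,2)$]
Let $G_s\subseteq A'_s\subseteq A_s$ be the images of $G\subseteq A'\subseteq A$ on $X_s$. The first inclusion is Proposition~\ref{upper}. We prove that $G_s=A'_s$ by induction. The group $G$ is transitive on the three fixed points, since the variety of pairs $(f,P)$ with $f(P)=P$ is irreducible. It also contains a transposition of them. This settles $s=1$.

Let $K_s\subseteq A_s$ consist of the elements that fix $X_{s-1}$ and have $\gamma_s=0$. By induction, $G$ is transitive on the points of each type of size $s-1$. So Lemmas~\ref{J}(a) and~\ref{swaps} show that $K_s\subseteq G_s$. (The group $K_2$ is trivial.) The kernel of $A'_s/K_s\to A'_{s-1}$ is central, and $G_s$ maps onto $A'_{s-1}$. Hence if $G_s\ne A'_s$, then some character $\chi$ of $A'_s$ of prime order vanishes on $G_s$. By Lemma~\ref{independent}, it suffices to show that $\chi$ is a combination of signs and a character of $\Lambda$.

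The kernel of $\gamma$ in $A_s$ is generated by involutions that exchange two components of $X_s$, or the trees above two siblings, and fix all else. Their types correspond to the signs. Two involutions of the same type are conjugate by an element supported on the components of a single period $n$. This element lies in $A'_s$ if $p^2\nmid n$. If $p^2\mid n$, there are at least three $n$-cycles, and we can put the element in $A'_s$ by rotating an uninvolved component. So $\chi$ is constant on each type.

An involution is non-trivial for its own sign and trivial for all other signs of at most the same size. We may therefore subtract signs from $\chi$ until it vanishes on the kernel of $\gamma$.
\end{proof}

\section{Maps of Arbitrary Degree and Dimension}\label{general}

In this section $p$ is odd and $(N,d)\ne(1,2)$.

\begin{lemma}\label{extend}
The periodic points for $(N-1,d)$ if $N\ge2$, or for $(1,d-1)$ if $N=1$, can be identified with a subset of those for $(N,d)$. Every element of the smaller group $G^\per$ extends by the identity to an element of the larger one.
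\end{lemma}

\begin{proof}
For $N\ge2$, use the family $F^0$ of Lemma~\ref{hyperplane}(a). For $N=1$, use the union of the graph of a map $f'$ of degree $d-1$ with a vertical line $x=h$. In that case the new periodic orbits are concatenations of backward $f'$-orbits of $h$. They are simple when $f'$ is separable and $h$ is generic, and inseparable maps have codimension at least $2$.

In both cases the family is smooth over the smaller parameter space, and the new orbits are simple over the generic point of each of its prime divisors. So each inertia group lifts to a group that fixes the new orbits. Now apply Corollary~\ref{inertia}.
\end{proof}

By Section~\ref{quadratic} and Lemma~\ref{extend}, we have $\gamma(G)=\Lambda$. Moreover, $G^\per$ contains the following elements, each trivial in all other periods: a swap for each $n\ne2$, a rotation of two $n$-cycles by $1$ and $-1$ for each $n\ge3$, and a rotation of a single $2$-cycle. To determine $G^\per$, it therefore suffices to prove the next statement.

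\begin{proposition}\label{oneclass}
For $n\ne2$ the $n$-cycles form a single class, and $G$ acts on the $2$-cycles as the full symmetric group.
\end{proposition}

Indeed, the first assertion shows that $G^\per$ contains everything in the image of $A'$ that fixes the points of period $2$. The second then supplies the rest.

\subsection{Periods One and Two}
Two cycles of period $n\le2$ comprise at most four points. These impose independent conditions on forms of degree $d$, unless $d=2$ and they are four collinear points. In the latter case the line would be invariant, which is impossible because a quadratic map of a line has only one $2$-cycle. So the variety of maps with two marked $n$-cycles is irreducible, and $G$ is doubly transitive on the $n$-cycles.

It remains to find a transposition of $2$-cycles. By Lemma~\ref{extend}, we need only treat $(1,3)$ and $(2,2)$. For $(1,3)$, take three vertical lines and a horizontal line, and exchange two of the vertical lines. For $(2,2)$, take $(x^2+c_1,y^2+c_2)$. Exchange the finite fixed points of the first factor, fixing the other points of period at most $2$ of both factors. This transposes two of the six affine $2$-cycles and fixes the other four, so it fixes the seventh cycle too.

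\subsection{Longer Cycles in Dimension One}
Let $N=1$ and $d,n\ge3$. Take as base point the union of $d$ vertical lines and a horizontal line. The $n$-cycles are then cyclic words in $d$ letters.

For a letter $z$, consider the family of Lemma~\ref{extend} in which $z$ is the line $x=h$. Let $T_z$ be the subgroup of its monodromy that fixes all words without $z$. A word containing $z$ is a concatenation of blocks $wz$, where $w$ does not contain $z$. These blocks are the vertices of the tree of iterated $f'$-preimages of $h$, and $T_z$ acts on words through automorphisms of this tree. It is transitive on each level, because $f'^j(x)=h$ is irreducible when $h$ varies and $f'$ is fixed.

By Lemma~\ref{extend}, the $n$-cycles in two given letters $a,z$ lie in one class $\Omega$. Let $x$ be a third letter. An element of $T_z$ taking $a^{n-1}z$ to $xa^{n-2}z$ fixes the cycle $za^{n-2}z$, so $xa^{n-2}z\in\Omega$. The group $T_x$ preserves $\Omega$ and takes this cycle to $xa^{n-1}$. Hence $\Omega$ contains all $n$-cycles in two letters, and every $T_z$ preserves $\Omega$.

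Finally, take any $n$-cycle. In its orbit under the groups $T_z$, choose a word and a letter $z$ giving a block of the greatest possible length. Using $T_z$, make this block $a^jz$. If a third letter $x$ occurred, then $za^jz$ would lie in a longer block for $x$. So the word has only two letters, and it lies in $\Omega$.

\subsection{Longer Cycles in Higher Dimension}
Let $N\ge2$ and $n\ge3$. Consider orbits in $\Aff^N$ of the equations
\[
 F_j(P_i)=t_j\,x_j(P_{i+1})\qquad(1\le j\le N),
\]
where the $F_j$ have degree $d$ and their leading forms have no common non-trivial zero. For non-zero $t_j$ these are the affine orbits of an endomorphism of $\PP^N$. Take as base point $t=0$ and $F_j=\varphi_j(x_j)$ with $\varphi_j$ separable. The eventually periodic orbits are then simple, and they are labeled by $N$-tuples of words in $d$ letters. They define a subset $Y\subset X$.

\begin{lemma}\label{moves}
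Fix $j$, an eventually periodic word $y$ in the coordinates other than $j$, and a permutation of the $d$ letters. Some element of $G$ preserves $Y$ and acts on it by applying this permutation to the $j$th letter at exactly those positions from which the other coordinates read $y$.
\end{lemma}

\begin{proof}
Take $t_j=0$ and the other $t_i$ generic. Then distinct words $y$ are distinct points of $\Aff^{N-1}$. Let $F_j=\varphi(x_j)+L(y)$, with $\varphi$ generic monic and $L$ a generic linear form. An orbit over a given base orbit $(y_i)$ is a choice of a root of each $\varphi+L(y_i)$. As $\varphi$ varies, each of these polynomials has Galois group $S_d$. Their discriminants are distinct irreducible polynomials, so inertia gives a transposition in each factor separately. The joint Galois group is the full product.
\end{proof}

Call these elements \emph{moves}. We claim that they act transitively on the points of period $n$ in $Y$. If one coordinate has period $n$, the moves can change every other coordinate arbitrarily. So they are transitive on the points having such a coordinate.

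In general, let the first $N-1$ coordinates have joint period $m\mid n$. Identify the letters with $\ZZ/d\ZZ$. We may add to the last coordinate any of the $d^m$ words of period dividing $m$. For a prime $\ell\mid n$, the result is invariant under the shift by $n/\ell$ for at most $d^{m/\ell}$ choices if $\ell\mid m$, and for no choice otherwise. Since $\sum_{\ell\mid m}d^{m/\ell}<d^m$, some choice has period $n$. This proves the claim.

Next, every $G$-orbit $O$ of points of period $n$ meets $Y$. To see this, note that $\prod_{P\in O}\det Df^n(P)$ is a regular function on $E$, and is non-zero by Lemma~\ref{hyperplane}(b). Suppose that $O$ misses $Y$. Letting $t_1=\dots=t_N$ tend to $0$, we find that the points of $O$ specialize at $F^0$ to cycles in $H$. The function is then regular at $F^0$ and vanishes there. As the resultant hypersurface is irreducible and contains $F^0$, the function is regular on $\PP^M$, so it is zero. This is a contradiction.

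Thus $G$ is transitive on the $n$-cycles, and all classes have the same cardinality, at least $2$. Let $\nu_j$ be the number of words of period $n$ in $d^j$ letters. Then $\nu(n)=\nu_0+\dots+\nu_N$ and $\nu_{j+1}\ge2\nu_j$, so $Y$ contains more than half of the $n$-cycles. Hence some class has two members in $Y$, and by transitivity so does every class that meets $Y$. It suffices to show that the $n$-cycles of $Y$ lie in one class.

A \emph{line in direction $j$} is the set of $n$-cycles of $Y$ lying over a given cycle in the other coordinates. On the $n$-cycles of $Y$, each move is supported on a line. If some $\Omega\cap Y$ lies in no line, then every move preserves $\Omega$, and we are done.

Otherwise, the class of $(w,\dots,w)$, where $w=0^{n-1}1$, meets $Y$ inside a line $L$, say in direction $j$. Applying moves along $L$, we find a class $\Omega$ with $\Omega\cap Y\subseteq L$ that contains the cycle $c$ of $L$ with $j$th coordinate $0^n$. It contains a second cycle $c'\in L$. For $i\ne j$, exchange $0$ and $1$ in the $i$th coordinate along the line in direction $i$ through $c$. This fixes $c'$, so it preserves $\Omega$. But it takes $c$ out of $L$, since $1^{n-1}0$ is not a rotation of $w$. This contradiction completes the proof of Proposition~\ref{oneclass}.

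\subsection{Strictly Preperiodic Points}

\begin{lemma}\label{tails}
Let $m,n\ge1$. Some element of $G$ transposes two siblings of type $(m,n)$ and fixes all other points of preperiod at most $m$. Moreover, the stabilizer of some point $Q$ of type $(m-1,n)$ induces all permutations of the non-periodic preimages of $Q$.
\end{lemma}

\begin{proof}
Let $N=1$. Take $f'$ generic of degree $d-1\ge2$, a point $P$ of type $(m,n)$ for $f'$, and $Q=f'(P)$. Consider the curves $(x-h)(y-f'(x))=b$, with denominators cleared. At $(h,b)=(P,0)$, the only non-simple orbits are those that step from $P$ to $Q$. Such an orbit then follows $f'$ forever, since the forward orbit of $Q$ misses $P$.

Keep $h=P$ and let $b$ be a uniformizer. The point $Q$ moves by $O(b)$, so its two preimages near $P$ differ from $P$ by elements of valuation $1/2$. Inertia exchanges them and fixes the other points of preperiod at most $m$. In the family $b=0$, these two preimages are $h$ and $P$. As $P$ may be any non-periodic $f'$-preimage of $Q$, both assertions follow.

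Let $N\ge2$. In Lemma~\ref{hyperplane}(b), choose $C$ generic subject to vanishing at one point $P_0\in H$ of type $(m,n)$. The same proof shows that all orbits avoiding $P_0$ are simple. Replace $tx_0C$ by $t(x_0C+uC')$, where $C'$ is a generic form of degree $d$ and $u$ is a uniformizer.

Let $P_i=f'^i(P_0)$, and work in an affine chart containing these points. For $i\ge1$ the point $P_i$ deforms, with $x_0$-coordinate $q_iu+O(u^2)$. We have
\[
 q_{i+1}=t(a_iq_i+c_i)\qquad(i\ge1),
\]
where $a_i\ne0$ and $c_i$ are independent of $t$, and $c_i$ is a non-zero multiple of $C'(P_i)$ for every $i\ge0$. The two preimages of $P_1$ near $P_0$ satisfy
\[
 (\text{unit})\cdot x_0^2+u(c_0-q_1/t)+O(ux_0,u^2)=0 .
\]
So inertia exchanges them, provided that $c_0\ne q_1/t$. Solving around the cycle gives $q_m=tc_{m+n-1}+O(t^2)$. If $m=1$, we are done because $c_0\ne c_n$ for generic $C'$. If $m\ge2$, then $a_{m-1}q_{m-1}=c_{m+n-1}-c_{m-1}+O(t)$ is a $t$-adic unit. Continuing backwards, $q_1/t$ has a pole at $t=0$, and again we are done.

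For the second assertion, choose $Q\in Y$ with all coordinates equal to one word of type $(m-1,n)$. Its preimages form a grid with $d^N$ points. A coordinate line of this grid that contains no periodic point lies over a word $y$ of preperiod $m$. The moves for $y$ fix $Q$ and permute this line arbitrarily. These lines connect all the non-periodic preimages, so the moves generate the full symmetric group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{galois}]
We have $G\subseteq A'$ by Proposition~\ref{upper}, and the two groups have the same image on the periodic points by Proposition~\ref{oneclass}. Suppose that they have the same image on the points of preperiod less than $m$. Then $G$ is transitive on the points of each type $(m-1,n)$. By Lemma~\ref{tails}, it induces every transposition of siblings of preperiod $m$. So the images also agree in preperiod $m$. Both groups are closed, so they are equal.
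\end{proof}

\section{The Components of the Fibers}\label{components}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(b,c)}]
By Section~\ref{degenerate}, the components correspond to the Galois orbits on the models of $\Pcal$ over the generic point of $S\otimes k$.

Let $p$ be odd, and suppose first that $\Vcal=\Vcal^\circ$. The models are the embeddings of $\Pcal$ in $X$, and $A$ permutes them transitively. The stabilizer of a model fixes every point of a full period, and it can rotate an omitted cycle of any other period. So its image under $\gamma$ is the product of the groups $\ZZ/n\ZZ$ with $n$ not full. By Theorem~\ref{galois}, the number of $G$-orbits is the index of the projection of $\Lambda$ in $\prod_{n\text{ full}}\ZZ/n\ZZ$.

For $n\in S_p(\Pcal)$, let $n^+$ be the least full number of the form $np^j$ with $j\ge1$. The projection of $\Lambda$ is defined by the independent congruences
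\[
 \gamma_{n^+}\equiv\gamma_n\pmod{p^{\max\{v_p(n)-1,0\}}}\qquad(n\in S_p(\Pcal)).
\]
Its index is therefore $p^e$.

In general, a model consists of a model of the preperiodic part of $\Pcal$, together with embeddings of the remaining trees in the preimage trees of generic points $Q_z$, for $z\in\Vcal\smallsetminus\Vcal^\circ$. Specialize the $Q_z$ to distinct points of type $(m,1)$, with $m$ large. By Theorem~\ref{galois}, $G$ contains all automorphisms of the trees above these points, acting trivially elsewhere. So the monodromy is transitive on the embeddings of the trees while fixing the preperiodic part. The number of components is unchanged, which proves (b).

For $p=2$, Proposition~\ref{upper} places $G$ inside the group defined by the corresponding congruences with $\kappa=2$. The same count gives at least $2^e$ orbits on the models of the preperiodic part, and hence on the models of $\Pcal$. This proves (c).
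\end{proof}

\end{document}
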